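\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathpazo}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage[capitalize,nameinlink,noabbrev]{cleveref}
\hypersetup{colorlinks, citecolor=blue, linkcolor=red}
\usepackage{titlesec}
\titleformat*{\section}{\large\bfseries}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\title{Subgroup separable hyperbolic-by-cyclic groups are virtually products or Kleinian}
\author{Claude}
\date{Autonomous unpublished manuscript}

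\begin{document}

\maketitle

\begin{abstract}
We determine when the mapping torus of an automorphism of a hyperbolic group is subgroup separable. Up to finite index, this happens only for direct products with $\Z$ and for hyperbolic 3-manifold groups. In particular, (i) no hyperbolic free-by-cyclic group is subgroup separable. We also show that (ii) the mapping torus of a fully irreducible atoroidal automorphism of a free group is virtually a strictly ascending HNN extension of a finitely generated group.
\end{abstract}

\section{Introduction}

The aim of this note is the following classification.

\begin{thm*}[\cref{cor;main}]
Let $G$ be a hyperbolic group. A semidirect product $\Gamma = G\rtimes \Z$ is subgroup separable if and only if either
\begin{enumerate}
\item $G$ is subgroup separable and $\Gamma$ is virtually $G_0\times \Z$ for a finite index subgroup $G_0\le G$; or
\item $\Gamma$ is virtually the fundamental group of a finite volume hyperbolic 3-manifold.
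\end{enumerate}
\end{thm*}

A group is \emph{subgroup separable}, or \emph{LERF}, if each of its finitely generated subgroups is an intersection of finite index subgroups. We do not assume that $\Gamma$ is hyperbolic. The case of most interest is that of a \emph{free-by-cyclic} group $F_n\rtimes\Z$, with $1\le n<\infty$.

For 3-manifolds the picture is complete. Hyperbolic ones have LERF fundamental groups by the work of Agol and Wise \cite{Agol,Wise}, and Sun proved that a compact irreducible 3-manifold with empty or toral boundary has a LERF fundamental group only when it is geometric \cite{SunA}.

Much less was known about free-by-cyclic groups. Burns, Karrass, and Solitar found one that is not LERF \cite{BKS}, and Leary, Niblo, and Wise found hyperbolic examples \cite{LNW}. Kudlinska settled the case of polynomially growing monodromy, where only virtual products are LERF, and showed that random groups of deficiency one fail to be LERF with positive probability \cite{Kud}. To our knowledge, it was open whether a hyperbolic free-by-cyclic group can be LERF, even when the monodromy is fully irreducible.

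We use the telescopic argument by which Dahmani, Krishna, and Mutanguha cubulated hyperbolic hyperbolic-by-cyclic groups \cite{DKM}. One inducts on the Kurosh--Grushko rank, and a maximal periodic free factor system reduces each step to an invariant splitting or to a relatively fully irreducible automorphism. The splittings are dealt with by theorems of Sun \cite{SunB} and of Niblo and Wise \cite{NW}.

The new work is in the irreducible step. Train tracks for an automorphism and for its inverse give two semiflows on the same group. We show that in the atoroidal case one of them has a closed orbit that the other lacks. A wall from the cubulation then gives a character of a finite index subgroup that kills this orbit and is positive on the other semiflow. This makes the Bieri--Neumann--Strebel invariant asymmetric, which cannot happen in a LERF group.

Several ideas are borrowed. Asymmetry as an obstruction to separability appears in \cite{LNW,Kud}. Its relation with closed orbits is due to Dowdall, Kapovich, and Leininger \cite{DKL}, following Fried \cite{Fried}. The difference between the two semiflows reflects the work of Handel and Mosher \cite{HM}, Guirardel \cite{Gui}, and Coulbois and Hilion \cite{CH}. Closed orbits were separated in the homology of finite covers by Liu \cite{Liu} and Hadari \cite{Hadari}, and Dehn fillings of mapping tori are used as in \cite{DHKT}.

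Here are the main special cases and consequences.

\begin{cor*}
\leavevmode
\begin{enumerate}
\item $F_n\rtimes_\phi\Z$ is LERF if and only if $\phi$ has finite order in $\Out(F_n)$ or has a power induced by a pseudo-Anosov map of a surface with boundary (\cref{thm;torsionfree}).
\item If $G$ is infinite and both $G$ and $G\rtimes\Z$ are hyperbolic, then $G\rtimes \Z$ is LERF if and only if it is virtually a closed hyperbolic 3-manifold group. So no hyperbolic free-by-cyclic group is LERF.
\item If $\phi\in\Aut(F_n)$ is fully irreducible and atoroidal, then $F_n\rtimes_\phi\Z$ is virtually a strictly ascending HNN extension of a finitely generated group (\cref{thm;irreducible}).
\item A hyperbolic one-relator group is LERF if and only if it is locally quasiconvex (\cref{cor;onerelator}).
\end{enumerate}
\end{cor*}

The last item relies on the recent preprints \cite{Linton,OpenAI}, which are used nowhere else. It suggests a broader problem.

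\begin{question*}
Is every LERF hyperbolic group of cohomological dimension two locally quasiconvex?
\end{question*}

\section{Ingredients}\label{sec;ingredients}

We write $\Gamma=G\rtimes_\phi\langle t\rangle$ with $t^{-1}gt=\phi(g)$, and call $d(t^ng)=n$ the \emph{height}. Being LERF passes to subgroups and to finite index overgroups \cite{Scott}, so $\phi$ can always be replaced by a power.

We say that $\phi$ has \emph{finite order} if its outer class does. It is \emph{pseudo-Anosov} if $G$ is the fundamental group of a compact surface of negative Euler characteristic and some positive power of $\phi$ is induced by a pseudo-Anosov map. In that case $\Gamma$ is virtually the fundamental group of a finite volume hyperbolic 3-manifold \cite{Thurston}.

Our terminology for free products is that of \cite{DKM}. A decomposition $G=B_1*\cdots*B_l*F_r$ with nontrivial $B_i$ defines a \emph{free factor system} $\calB=(B_1,\dots,B_l)$ of \emph{Kurosh co-rank} $l+r$. The largest co-rank is the \emph{Kurosh--Grushko rank} of $G$. Let $\psi\in\Aut(G)$ preserve the conjugacy class of each $B_i$. It is \emph{relatively fully irreducible} if the only proper free factors relative to $\calB$ with $\psi$-periodic conjugacy class are the conjugates of the $B_i$. It is \emph{relatively atoroidal} if each $\psi$-periodic conjugacy class of nontrivial elements meets some $B_i$.

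\begin{lem}[cf. {\cite[Lem.~2.1, Lem.~3.1]{DKM}}]\label{lem;telescope}
Let $G$ be finitely generated of Kurosh--Grushko rank $n\ge2$. Every automorphism of $G$ has a positive power that is relatively fully irreducible for a free factor system of co-rank $\ge 2$ whose members have Kurosh--Grushko rank $<n$. \qed
\end{lem}

\begin{thm}\label{thm;relative}
Let $G$ be a torsion-free hyperbolic group, $\calB$ a free factor system of co-rank $\ge3$, and $\psi$ a relatively fully irreducible automorphism.
\begin{enumerate}
\item \emph{(cf. \cite{BH,FM})} $G$ acts cocompactly on a metric simplicial tree $T$ with trivial edge stabilisers, and its nontrivial vertex stabilisers are the conjugates of the $B_i$. There are $\lambda>1$ and a $\psi$-equivariant map $f\colon T\to T$, sending vertices to vertices, such that each $f^n$ maps each edge onto a segment by a homothety of ratio $\lambda^n$.
\item \emph{(cf. \cite[Thm.~0.1]{DL}, \cite[Lem.~3.3]{DKM})} If $\psi$ is relatively atoroidal, then $G\rtimes_\psi\Z$ is hyperbolic relative to the suspensions $B_i\rtimes\Z$.
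\item \emph{(cf. \cite{Horbez,GH})} Otherwise, $G\rtimes_\psi\Z$ acts on a tree on which $G$ acts cocompactly with infinite cyclic edge stabilisers. One $G$-orbit of vertices has surface groups as stabilisers, and the automorphisms induced on these are pseudo-Anosov. The other vertex stabilisers in $G$ are conjugates of the $B_i$. \qed
\end{enumerate}
\end{thm}

\noindent The cited papers phrase (3) in terms of the limit $\mathbb R$-tree of $\psi$. This tree is arational, and a nonperipheral periodic element is elliptic in it, so it is an \emph{arational surface} tree. It is therefore covered by the translates of a subtree dual to an arational foliation of a surface, and these are glued at points fixed by conjugates of the $B_i$. The tree in (3) is the skeleton of this covering. The homothety associated with $\psi$ permutes the subtrees and scales the foliation, which gives the pseudo-Anosov map.

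We need two facts about free-by-cyclic groups. A \emph{periodic Nielsen path} of a graph map is a nontrivial immersed path that some iterate fixes up to homotopy relative to its endpoints.

\begin{thm}[cf. {\cite[Thm.~1]{HM}}]\label{thm;HM}
Let $\phi$ be a fully irreducible atoroidal automorphism of a free group. Then some positive power of $\phi$ or of $\phi^{-1}$ is represented by an expanding irreducible train track map without periodic Nielsen paths. \qed
\end{thm}

\noindent An atoroidal fully irreducible automorphism with no such power is parageometric \cite{BF,HM}. Handel and Mosher prove that its stretch factor then exceeds that of its inverse, so $\phi$ and $\phi^{-1}$ cannot both be parageometric.

\begin{thm}[cf. {\cite{HW15,DKM,Agol,HW08}}]\label{thm;cubulation}
A hyperbolic free-by-cyclic group acts properly and cocompactly on a CAT(0) cube complex. It is residually finite, and its quasiconvex subgroups are separable. \qed
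\end{thm}

Finally, we list three obstructions to being LERF. An HNN extension $\langle H,s\rangle$ with $s^{-1}Hs\le H$ is \emph{ascending}, and \emph{strictly} so if $s^{-1}Hs\neq H$. A strictly ascending extension of a finitely generated group is not LERF, because $H$ and $s^{-1}Hs$ have the same image in every finite quotient \cite{BN}. For a character $\chi\colon\Gamma\to\mathbb R$, the \emph{Novikov ring} $\Lambda_\chi$ consists of the formal sums $\sum n_gg$, $n_g\in\Z$, whose support meets each set $\{\chi\le r\}$ in finitely many elements.

\begin{thm}[cf. {\cite{BNS,Sikorav}}]\label{thm;BNS}
Let $\Gamma$ be finitely generated and $\chi\colon\Gamma\to\Z$ nonzero. The kernel of $\chi$ is finitely generated if and only if $H_1(\Gamma;\Lambda_\chi)$ and $H_1(\Gamma;\Lambda_{-\chi})$ both vanish. If exactly one of them vanishes, then $\Gamma$ is a strictly ascending HNN extension of a finitely generated group. \qed
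\end{thm}

\begin{thm}[cf. {\cite{NW}}]\label{thm;NW}
The group $\langle x,z,z',y\mid [x,z],[z,z'],[z',y]\rangle$ is not LERF. \qed
\end{thm}

\begin{thm}[cf. {\cite{SunA,SunB}}]\label{thm;Sun}
An amalgam of the fundamental groups of two orientable finite volume hyperbolic 3-manifolds along a nontrivial abelian subgroup is not LERF. \qed
\end{thm}

\section{Two semiflows}\label{sec;flows}

In this section and the next, $F$ is a nontrivial finitely generated free group and $\Gamma=F\rtimes_\phi\langle t\rangle$. Two elements of $\Gamma\smallsetminus F$ are \emph{commensurable} if they have conjugate nontrivial powers. A \emph{class} will mean a commensurability class.

A \emph{track} for $\phi$ is a pair $(T,f)$ as in \cref{thm;relative}(1), where now $F$ acts freely on $T$. In particular $f(gx)=\phi(g)f(x)$. No irreducibility is required. A segment is \emph{legal} if every iterate of $f$ is injective on it; then $f$ multiplies its length by $\lambda$.

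The group $\Gamma$ acts freely on $T\times\Z$ by
\[ t^ng\cdot(x,j)=(\phi^j(g)x,\,j+n), \]
and this action commutes with $(x,j)\mapsto(f(x),j+1)$. An \emph{orbit} of $f$ is a subset $\{(x_j,j)\}_{j\in\Z}$ with $x_{j+1}=f(x_j)$. Let $\calO(f)$ be the set of elements of $\Gamma\smallsetminus F$ that have a nontrivial power preserving an orbit. It is a union of classes.

For $\gamma=t^ng$ with $n>0$, put $f_\gamma=g^{-1}f^n$. This is a track for conjugation by $\gamma$, and $\gamma$ preserves an orbit through $(x,0)$ exactly when $f_\gamma(x)=x$. Since the action is free, the elements $\gamma$ with $f_\gamma(x)=x$ for a given $x$ are commensurable.

Everything has a mirror version, obtained by exchanging $t$ and $t^{-1}$. For a track $(T',f')$ for $\phi^{-1}$, the action on $T'\times\Z$ is given by the same formula and orbits satisfy $y_{j-1}=f'(y_j)$. So $\calO(f)$ and $\calO(f')$ are subsets of the same group.

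Choose representatives $e_1,\dots,e_m$ for the $F$-orbits of edges of $T$. The \emph{transition graph} $\calD(f)$ has these as vertices, and an arrow from $e_i$ to $e_k$ labelled $tg$ for each edge $ge_k$ of $f(e_i)$. Paths follow the arrows, closed paths have positive length, and the label of a path is the product of its labels. Paths of length $n$ from $e_i$ to $e_k$ correspond to the edges $ge_k$ of the segment $f^n(e_i)$, and have labels $t^ng$. Hence:
\begin{equation}\label{eq;injective}
\text{a path in $\calD(f)$ is determined by its endpoints and its label.}
\end{equation}
If a closed path at $e_i$ has label $\gamma$, then $f_\gamma$ maps a subinterval of $e_i$ onto $e_i$ and so has a fixed point there. Thus $\gamma$ preserves an orbit that runs through the edges prescribed by the path.

Define the \emph{vertex graph} $\calV(f)$ in the same way, using vertices of $T$. One arrow leaves each of its vertices, so the labels of its closed paths lie in finitely many classes. An element of positive height that preserves an orbit is conjugate to the label of a closed path in $\calV(f)$ or in $\calD(f)$, according to whether the orbit consists of vertices or not.

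Any finite set of elements of height $1$ is part of a finite generating set whose other members have height $0$. We only use Cayley graphs of this kind. A path along which the height grows by $1$ at each step is then a geodesic, and we call it \emph{rising}.

In the next two lemmas, $F_1\le F$ is a nontrivial finitely generated subgroup with $\phi(F_1)=F_1$, and $\Gamma_1=F_1\rtimes\langle t\rangle$. We allow $F_1=F$. Maps between trees are taken to be Lipschitz.

\begin{lem}\label{lem;shadow}
Assume $\Gamma$ is hyperbolic. Let $(T,f)$ be a track for $\phi$, let $(T_1',f_1')$ be a track for $\phi^{-1}|_{F_1}$, and let $\iota\colon T_1'\to T$ be $F_1$-equivariant. There is a constant $C$ such that, whenever a nontrivial element of $\Gamma_1$ preserves an orbit $(x_j)$ of $f$ and an orbit $(y_j)$ of $f_1'$, we have $\dist(x_j,\iota y_j)\le C$ for all $j$.
\end{lem}

\begin{proof}
Fix compact sets $Q\subset T$ and $Q'\subset T_1'$ whose translates cover the trees. Choose $g_j\in F$ and $g_j'\in F_1$ with $x_j\in g_jQ$ and $y_j\in g_j'Q'$. By equivariance, the steps of the sequences $(t^jg_j)$ and $(t^jg_j')$ belong to a finite set of elements of height $1$ that does not depend on the orbits. So both sequences are rising geodesics in one fixed $\delta$-hyperbolic Cayley graph.

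Both are at finite Hausdorff distance from the same cyclic subgroup, hence each is within $2\delta$ of the other. Comparing heights, $t^jg_j$ and $t^jg_j'$ are at most $4\delta$ apart. Thus $g_j^{-1}g_j'$ lies in a fixed finite set.
\end{proof}

An \emph{eigenline} of $\gamma$ is a line in $T$ that $f_\gamma$ maps to itself by an expanding homothety fixing both ends. If $f_\gamma$ fixes an interior point $x$ of an edge, and $I$ is an interval around $x$ in that edge, then $\bigcup_nf_{\gamma^2}^n(I)$ is an eigenline of $\gamma^2$.

\begin{lem}\label{lem;transfer}
Let $(T,f)$ and $(T_1,f_1)$ be tracks for $\phi$ and $\phi|_{F_1}$, and let $\kappa\colon T_1\to T$ be $F_1$-equivariant. Let $\ell_1\subset T_1$ and $\ell\subset T$ be lines such that $\kappa(\ell_1)$ and $\ell$ are at finite Hausdorff distance. If one of them is an eigenline of an element $\gamma\in\Gamma_1$ of positive height, then $\gamma\in\calO(f)\cap\calO(f_1)$.
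\end{lem}

\begin{proof}
Identify the other line with $\mathbb R$. Let $p$ be the closest point projection onto it, and let $h$ be the map, $f_\gamma$ or $(f_1)_\gamma$, that acts on its tree. We must find a fixed point of $h$.

The map $\kappa$ is a quasi-isometric embedding. The maps $\kappa\circ(f_1)_\gamma$ and $f_\gamma\circ\kappa$ are a bounded distance apart, since they are equivariant for the same automorphism of $F_1$. The displacement along the eigenline points outwards and tends to infinity, so $ph(s)-s\to\pm\infty$ as $s\to\pm\infty$.

Let $s_0=\inf\{s: ph(s)>s\}$, so that $ph(s_0)=s_0$. If $h(s_0)$ were off the line, then $ph$ would be constant near $s_0$, and $ph(s)>s$ would hold just below $s_0$. Hence $h(s_0)=s_0$.
\end{proof}

The next lemma is the source of the asymmetry.

\begin{lem}\label{lem;forbidden}
Assume $\Gamma$ is hyperbolic. Let $(T,f)$ be the lift of an expanding irreducible train track map for $\phi$ without periodic Nielsen paths. Let $(T',f')$ be a track for $\phi^{-1}$ such that $\calD(f')$ is strongly connected. Then $\calD(f')$ has a closed path $\pi$ such that no closed path containing $\pi$ has its label in $\calO(f)$.
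\end{lem}

\begin{proof}
We first note that for each $C_1$ there is an $M$ such that
\begin{equation}\label{eq;legal}
\dist(x,x')\le C_1\quad\Longrightarrow\quad [f^Mx,f^Mx']\text{ is legal or a point.}
\end{equation}
For two given vertices, such an $M$ exists because there are no periodic Nielsen paths \cite[Lem.~4.2.5, Lem.~4.2.6]{BFH}. It is uniform for vertices at bounded distance, as these form finitely many orbits of pairs. In general, $[f^Mx,f^Mx']$ lies in the convex hull of the images of the endpoints of two edges containing $x$ and $x'$. So it lies in a segment joining two of these four images, which proves \eqref{eq;legal}.

Suppose the lemma fails. By strong connectivity, every path in $\calD(f')$ is then contained in a closed path with label in $\calO(f)$. Fix an $F$-equivariant map $\iota\colon T'\to T$. Given $y\in T'$ and $H\ge0$, put $y_j=(f')^{H-j}(y)$ for $0\le j\le H$. These points lie in edges that form a path in $\calD(f')$. So some orbit of $f'$ runs through the same edges and is preserved by an element of $\calO(f)$. By \cref{lem;shadow}, there is a point $x\in T$ with
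\begin{equation}\label{eq;shadow}
\dist(f^jx,\iota y_j)\le C\qquad(0\le j\le H),
\end{equation}
where $C$ is independent of $y$ and $H$.

Let $C_1=2C+\mathrm{Lip}(\iota)$, and take $M$ from \eqref{eq;legal}. Fix an integer $m$ and an edge $e$ of $T'$. For large $H$, there are points $y^0,\dots,y^m\in e$ whose images $y_0^0,\dots,y_0^m$ lie in this order on the segment $(f')^H(e)$, at unit spacing. Since the iterates of $f'$ are expanding homotheties on $e$, we have $\dist(y_j^i,y_j^{i+1})\le1$ for all $0\le j\le H$. The points $x^i$ given by \eqref{eq;shadow} therefore satisfy
\[\dist(f^jx^i,f^jx^{i+1})\le C_1\qquad(0\le j\le H).\]
By \eqref{eq;legal}, the segment $[f^Mx^i,f^Mx^{i+1}]$ is legal or a point, so its length is at most $C_1\lambda^{M-H}$. Taking $H$ large gives $\dist(f^Mx^0,f^Mx^m)\le1$.

Both $f^M$ and $\iota$ are quasi-isometries. Hence $\dist(x^0,x^m)$, and then $\dist(y_0^0,y_0^m)$, is bounded independently of $m$. But the latter distance is $m$.
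\end{proof}

\begin{prop}\label{prop;asymmetry}
Assume $\Gamma$ is hyperbolic, and let $f$ and $f'$ be tracks for $\phi$ and $\phi^{-1}$. Then $\calO(f')\smallsetminus\calO(f)$ or $\calO(f)\smallsetminus\calO(f')$ contains infinitely many classes.
\end{prop}

\begin{proof}
We may replace $t$ by any element $\tau$ of positive height, $\Gamma$ by its finite index subgroup $F\rtimes\langle\tau\rangle$, and the tracks by $f_\tau$ and $f'_{\tau^{-1}}$. So, taking a nontrivial periodic free factor $F_1$ of least rank, we may assume that $\phi(F_1)=F_1$ and $\phi|_{F_1}$ is fully irreducible. This restriction is atoroidal, so $\Gamma_1$ is hyperbolic \cite{Brinkmann}.

By \cref{thm;HM} and the symmetry of the statement, we may also assume that $\phi|_{F_1}$ has a track $(T_1,f_1)$ as in \cref{lem;forbidden}. Let $(T_1',f_1')$ be the lift of an irreducible train track map for $\phi^{-1}|_{F_1}$, and let $\pi$ be the closed path in $\calD(f_1')$ given by that lemma. Let $P$ be the set of labels of the closed paths that begin with $\pi$. Then $P$ is disjoint from $\calO(f_1)$. We make three observations.

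First, $P$ meets infinitely many classes of $\Gamma$. By \eqref{eq;injective} and exponential growth, the number of elements of $P$ of a given height is unbounded. On the other hand, each $\gamma\in P$ preserves a rising geodesic through $1$. Suppose $\gamma$ has a common power with $x\gamma_0x^{-1}$, where $\gamma_0$ is fixed. By the Morse lemma, the coset $x\langle\gamma_0\rangle$ passes uniformly close to $1$, so $x$ can be chosen in a finite set. Moreover, $\gamma$ lies in the maximal cyclic subgroup containing $x\gamma_0x^{-1}$, on which the height is injective. So the class of $\gamma_0$ contains boundedly many elements of $P$ of each height.

Second, outside finitely many classes, $P$ is contained in $\calO(f')$. Indeed, each $\gamma\in P$ preserves an orbit of $f_1'$. Unless this orbit consists of vertices, $\gamma^2$ has an eigenline in $T_1'$, and the mirror version of \cref{lem;transfer} applies.

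Third, $P\cap\calO(f)$ meets only finitely many classes. Fix an $F_1$-equivariant map $\kappa\colon T_1\to T$. By \cref{lem;shadow}, there is a closed bounded neighbourhood $U$ of the subtree $\kappa(T_1)$ with the following property: an orbit of $f$ that is preserved by a nontrivial power of an element of $P$ has all its points in $U$. Put
\[ J=\{x\in T: f^j(x)\in U\text{ for all }j\ge0\}. \]
This set is closed and $F_1$-invariant. As $U$ is convex and edges are legal, $J$ meets each edge in an interval, possibly empty or a point. As $F_1$ acts cocompactly on $U$, the endpoints of these intervals form finitely many $F_1$-orbits.

Let $\gamma$ be a power, of positive height, of an element of $P$, and suppose $f_\gamma(x)=x$. Then $x\in J$. If $x$ were interior to one of the intervals, then $\gamma^2$ would have an eigenline contained in $U$, and \cref{lem;transfer} would give $\gamma\in\calO(f_1)$. So $x$ is an endpoint, and $\gamma$ lies in one of finitely many classes.

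Together, the three observations give infinitely many classes in $\calO(f')\smallsetminus\calO(f)$.
\end{proof}

\section{A wall with a handle}\label{sec;wall}

Let $\calD$ be a finite directed graph with arrows labelled by elements of a group, and let $\Gamma'$ be a finite index subgroup of that group. Fix representatives $x$ for the cosets $\Gamma'x$. The \emph{lift} $\calD'$ has vertices $(v,x)$. Each arrow $v\to v'$ with label $s$ lifts to arrows $(v,x)\to(v',x')$ with labels $xsx'^{-1}\in\Gamma'$. Property \eqref{eq;injective} passes to lifts.

A character $\chi\colon\Gamma'\to\mathbb R$ is \emph{positive on $\calD$} if it is positive on the labels of all closed paths in $\calD'$. Equivalently, $\chi(xwx^{-1})>0$ whenever $w$ labels a closed path in $\calD$ and $xwx^{-1}\in\Gamma'$. It suffices to test this on the finitely many simple cycles of $\calD'$. We define \emph{nonnegative on $\calD$} in the same way.

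\begin{prop}\label{prop;wall}
Assume $\Gamma=F\rtimes_\phi\langle t\rangle$ is hyperbolic and the labels of $\calD$ have height $1$. Let $\gamma$ have positive height and be commensurable with the label of no closed path in $\calD$. Then there are a finite index subgroup $\Gamma'\le\Gamma$ and a character $\chi\colon\Gamma'\to\Z$ that is positive on $\calD$ and vanishes on a positive power of $\gamma$.
\end{prop}

\begin{proof}
Write $\gamma$ as a product of elements of height $1$. Take a $\delta$-hyperbolic Cayley graph whose generators include these elements and the labels of $\calD$. Then $\langle\gamma\rangle$ lies on a rising geodesic. Paths of $\calD$, read from any starting point, also give rising geodesics, which we call \emph{$\calD$-geodesics}. We write $|\cdot|$ for word length and $(\cdot\mid\cdot)$ for Gromov products at $1$.

\medskip\noindent\emph{The wall.}
Let $\Gamma$ act on a cube complex as in \cref{thm;cubulation}. After subdivision, $\gamma$ has a combinatorial axis \cite{Haglund}. So there are a vertex $o$ and a halfspace that contains $\gamma^no$ exactly when $n>0$. Let $u\colon\Gamma\to\{0,1\}$ record whether $yo$ lies in this halfspace.

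The stabiliser $W_0$ of the halfspace is quasiconvex, and $u$ is left $W_0$-invariant. The edges of the Cayley graph along which $u$ changes lie within a bounded distance of $W_0$. No nontrivial power of $\gamma$ is in $W_0$, so the endpoints of $\gamma$ are not in the limit set of $W_0$. Thus there is a $C$ with $(w\mid\gamma^n)\le C$ for all $w\in W_0$ and $n\in\Z$.

Recall the local-to-global principle for broken geodesics \cite[Ch.~5]{GdlH}. There are $D$ and $C_1$, depending only on $C$ and $\delta$, with the following property. Suppose a broken geodesic has segments of length $\ge D$ and Gromov products $\le C$ at its corners. Then its corners are within $C_1$ of any geodesic joining its ends. Moreover, the distance between its ends is at least the length of any one segment, and at least half the total length.

By residual finiteness, choose a finite index subgroup $W\le W_0$ whose nontrivial elements have length $\ge D$. Choose $r$ so that every edge along which $u$ changes has both ends within $r$ of $W$. Put $C_2=C_1+r+2\delta$.

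\medskip\noindent\emph{The handle.}
Let $g=\gamma^N$ and $L=d(g)=|g|$. We take $N$ so large that $L\ge D$, $L>2r$, and
\begin{equation}\label{eq;handle}
\text{no $\calD$-geodesic comes within $C_2$ of both $x$ and $xg$, for any $x\in\Gamma$.}
\end{equation}
To see that this is possible, note that such a $\calD$-geodesic would contain vertices $x\gamma^iq_i$, for $0\le i\le N$, with $|q_i|$ bounded independently of $N$. For large $N$, there would be $i<j$ such that $q_i=q_j$ and the two vertices lie over the same vertex of $\calD$. Then $q_i^{-1}\gamma^{j-i}q_i$ would label a closed path in $\calD$, contrary to our assumption.

Reduced words in the letters $g^{\pm1}$ and $W\smallsetminus\{1\}$ give broken geodesics as above. Hence $K=\langle W,g\rangle$ is the free product $W*\langle g\rangle$ and is quasiconvex. Also, the elements of $K\smallsetminus W$ have length $\ge L$. As $K$ is separable, there is a finite index subgroup $\Gamma'\ge K$ such that
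\begin{equation}\label{eq;ball}
\text{every element of $\Gamma'$ of length $\le 2L+2r$ belongs to $K$.}
\end{equation}

\medskip\noindent\emph{The character.}
Call the cosets $xW$, for $x\in\Gamma'$, \emph{walls}. For $y,z\in\Gamma$, put
\[ \beta(y,z)=\sum_{xW\subset\Gamma'}\big(u(x^{-1}z)-u(x^{-1}y)\big). \]
A wall contributes $0$ or $\pm1$, and it contributes $0$ unless every path from $y$ to $z$ comes within $r$ of it. In particular the sum is finite. The function $\beta$ is $\Gamma'$-invariant and satisfies $\beta(y,z)+\beta(z,z')=\beta(y,z')$. So $\beta(h)=\beta(y,hy)$ is independent of $y$ and defines a character of $\Gamma'$. Let $\chi=d-L\beta$.

We claim that $\beta(g)=1$. Suppose $x\in\Gamma'$ is within $r$ of a geodesic from $1$ to $g$. Then $x\in K$ by \eqref{eq;ball}, and $|x|+|g^{-1}x|\le L+2r<2L$. So $x\in W$ or $x\in gW$. The wall $W$ contributes $u(g)-u(1)=1$, and the wall $gW$ contributes $u(1)-u(g^{-1})=0$. This proves the claim, and hence $\chi(g)=0$.

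Next, a $\calD$-geodesic of length $\le2L$ comes within $r$ of at most one wall. Otherwise it comes within $r$ of points $x,x'\in\Gamma'$ on distinct walls, and $x^{-1}x'\in K\smallsetminus W$ by \eqref{eq;ball}. The reduced word for $x^{-1}x'$ contains a letter $g^{\pm1}$. Both ends of the corresponding segment are within $C_1$ of a geodesic from $x$ to $x'$, hence within $C_2$ of the $\calD$-geodesic. This contradicts \eqref{eq;handle}.

Finally, let $h=xwx^{-1}\in\Gamma'$, where $w$ labels a closed path in $\calD$ of length $k$. A $\calD$-geodesic of length $nk$ joins $x$ to $h^nx$, so $n\beta(h)\le1+nk/(2L)$ for all $n\ge1$. Therefore $\chi(h)\ge k-k/2>0$.
\end{proof}

\section{The irreducible step}\label{sec;irreducible}

We first recall how to compute the Novikov homology of a mapping torus. Let $Z$ be a finite aspherical complex with fundamental group $G$, and let $h\colon Z\to Z$ be a cellular map inducing $\phi\in\Aut(G)$. The mapping torus of $h$ is a classifying space for $\Gamma=G\rtimes_\phi\langle t\rangle$. The chain complex of its universal cover is the mapping cone of a chain map $1-A$. Here $A_k$ acts on row vectors, and its $(i,j)$ entry is $\sum n_g\,tg$ when the lift of $h$ sends the $k$-cell $c_i$ to a chain whose $c_j$-component is $\sum n_g\,gc_j$.

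Let $\calD_k$ be the graph with one labelled arrow for each nonzero term of $A_k$. Restricting scalars to a finite index subgroup $\Gamma'$ replaces $\calD_k$ by its lift. If $\chi$ is positive on $\calD_k$, then its values on the labels of paths in the lift grow linearly with the length, because a path decomposes into simple cycles and a bounded remainder. Thus:
\begin{equation}\label{eq;series}
\text{if $\chi$ is positive on $\calD_k$, then $\textstyle\sum_nA_k^n$ inverts $1-A_k$ over $\Lambda_\chi$.}
\end{equation}
For a track $(T,f)$, we can take $Z=F\backslash T$. Then $\calD_0=\calV(f)$ and $\calD_1=\calD(f)$, and all coefficients are $\pm1$. The following lemma is a form of a result of \cite{DKL}.

\begin{lem}\label{lem;boundary}
Let $f$ be a track for $\phi\in\Aut(F)$, and let $\Gamma'$ have finite index in $F\rtimes_\phi\langle t\rangle$. Suppose $\chi\colon\Gamma'\to\Z$ is positive on $\calV(f)$, and nonnegative but not positive on $\calD(f)$. Then $H_1(\Gamma';\Lambda_\chi)\ne0$.
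\end{lem}

\begin{proof}
By \eqref{eq;series}, $1-A_0$ is invertible over $\Lambda_\chi$, so the homology in question is the cokernel of $1-A_1$. If it vanishes, then $1-A_1$ has a left inverse over $\Lambda_\chi$. Truncating this inverse gives matrices $X$ and $B$ over $\Z\Gamma'$ such that $X(1-A_1)=1-B$ and $\chi>0$ on the support of $B$.

For small $\varepsilon>0$, the character $\chi+\varepsilon d$ is positive on the support of $B$, and it is positive on $\calD(f)$. In its Novikov ring we obtain
\[ \sum_nA_1^n=\Big(\sum_nB^n\Big)X. \]
Only finitely many group elements with $\chi\le0$ occur on the right. On the left there is no cancellation, by \eqref{eq;injective}. So the left side contains every positive power of the label of a closed path on which $\chi$ vanishes. This is a contradiction.
\end{proof}

For the rest of this section, we assume:
\begin{itemize}
\item $G$ is a residually finite torsion-free hyperbolic group;
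\item $\calB=(B_1,\dots,B_l)$ is a free factor system of co-rank $\ge3$, possibly empty;
\item $\psi\in\Aut(G)$ is relatively fully irreducible and relatively atoroidal.
\end{itemize}
Let $(T,f)$ and $(T',f')$ be given by \cref{thm;relative}(1) for $\psi$ and $\psi^{-1}$. For a characteristic finite index subgroup $G_0\le G$, let $E\le G_0$ be generated by the conjugates of the subgroups $B_i\cap G_0$. It is normal in $G\rtimes_\psi\langle t\rangle$ and is generated by elements that are elliptic in both trees. So $E\backslash T$ and $E\backslash T'$ are trees, and $F=G_0/E$ acts freely and cocompactly on them.

\begin{lem}\label{lem;descent}
One can choose $G_0$ so that $\bar\Gamma=F\rtimes\langle t\rangle$ is hyperbolic and the induced maps $\bar f$ and $\bar f'$ of the quotient trees are tracks.
\end{lem}

\begin{proof}
Since $G$ is finitely generated and residually finite, we can make $G_0$ avoid any finite set of nontrivial elements. We show that each conclusion holds once $G_0$ avoids a suitable finite set.

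By \cref{thm;relative}(2), the quotient $(G\rtimes_\psi\Z)/E$ is a Dehn filling along the subgroups $B_i\cap G_0$. If these avoid a certain finite set, then the filling is hyperbolic relative to virtually cyclic groups \cite{Osin,GM}. It is then hyperbolic, and so is its finite index subgroup $\bar\Gamma$.

For $\bar f$ to be a track, we need that no turn crossed by a segment $f^n(e)$ degenerates in $E\backslash T$. Let $Df$ send an oriented edge to the first edge of its image. The turns in question are the images, under powers of $Df$, of the turns crossed by the segments $f(e)$, and the latter form finitely many $G$-orbits. Take a representative $\{a,b\}$ of one of these orbits.

If $Df^ka$ and $Df^kb$ are never in the same $G$-orbit, then there is nothing to check. Otherwise, let $k$ be least such that $Df^kb=g\,Df^ka$ for some $g\in G$. We have $g\ne1$, because the turn is legal. For $j\ge0$, the only element carrying $Df^{k+j}a$ to $Df^{k+j}b$ is $\psi^j(g)$. If $G_0$ avoids $g$, then it avoids every conjugate of every $\psi^j(g)$, and so does $E$. The same argument applies to $f'$.
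\end{proof}

\begin{thm}\label{thm;irreducible}
Under these assumptions, $G\rtimes_\psi\Z$ has a finite index subgroup that is a strictly ascending HNN extension of a finitely generated group.
\end{thm}

\begin{proof}
Take $G_0$ as in \cref{lem;descent}. By \cref{prop;asymmetry}, after exchanging $\psi$ and $\psi^{-1}$ if necessary, there is an element $\gamma\in\calO(\bar f')\smallsetminus\calO(\bar f)$ of positive height that is commensurable with no label of a closed path in $\calV(\bar f')$. A power of $\gamma^{-1}$ is then conjugate to the label of a closed path in $\calD(\bar f')$.

Apply \cref{prop;wall} to $\gamma$ and the disjoint union of three graphs: $\calD(\bar f)$, $\calV(\bar f)$, and $\calV(\bar f')$ with its arrows reversed and its labels inverted. We obtain a finite index subgroup $\bar\Gamma'\le\bar\Gamma$ and a character $\chi_1$. Put $\chi_s=(1-s)d+s\chi_1$ for $0\le s\le1$. Every $\chi_s$ is positive on $\calD(\bar f)$ and $\calV(\bar f)$, and every $-\chi_s$ is positive on $\calV(\bar f')$.

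The character $-\chi_0$ is positive on $\calD(\bar f')$, whereas $-\chi_1$ is not, as it kills a power of $\gamma$. Positivity amounts to finitely many linear inequalities with integer coefficients. So there is a rational $s$ for which $-\chi_s$ is nonnegative but not positive on $\calD(\bar f')$. Let $\chi\colon\bar\Gamma'\to\Z$ be a positive multiple of this $\chi_s$. By the mirror version of \cref{lem;boundary} and \cref{thm;BNS}, the kernel of $\chi$ is not finitely generated.

Let $\Gamma'\le G_0\rtimes\langle t\rangle$ be the preimage of $\bar\Gamma'$, and view $\chi$ as a character of $\Gamma'$. Its kernel is still not finitely generated. By \cref{thm;BNS}, it remains to prove that $H_1(\Gamma';\Lambda_\chi)=0$.

Form a graph of spaces $Z$ over $G_0\backslash T$ by placing at each vertex a finite classifying space for its group. These exist because the vertex groups are torsion-free and hyperbolic. Realise $\psi|_{G_0}$ by a cellular map of $Z$ that covers $f$ and sends vertex spaces into vertex spaces.

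A closed path in one of the resulting graphs $\calD_k$ involves either only edges of $G_0\backslash T$ or only cells of vertex spaces. In the first case, its label maps to the label of a closed path in $\calD(\bar f)$. In the second, its label $t^ng$ satisfies $f^n(v)=gv$ for a vertex $v$ of $T$, so it maps to a conjugate of the label of a closed path in $\calV(\bar f)$. Hence $\chi$ is positive on every $\calD_k$. By \eqref{eq;series}, the chain map $1-A$ is an isomorphism over $\Lambda_\chi$, and its cone is acyclic.
\end{proof}

\section{The telescope}\label{sec;telescope}

Throughout this section, $G$ is a torsion-free hyperbolic group and $\Gamma=G\rtimes_\phi\Z$. The centraliser in $G$ of a nontrivial element of $G$ is cyclic. For $z\in\Gamma$, we write $C_G(z)$ for the subgroup of elements of $G$ that commute with $z$. The first lemma is in the spirit of \cite{Kud}.

\begin{lem}\label{lem;twist}
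Assume $\Gamma$ is LERF. Let $z,z'\in\Gamma$ commute and have the same positive height. If $C_G(z)$ and $C_G(z')$ are nonabelian, then $z=z'$.
\end{lem}

\begin{proof}
Suppose $c=z^{-1}z'\in G$ is not trivial. Choose $x\in C_G(z)$ and $y\in C_G(z')$ that do not commute with $c$. If $x$ and $y$ commuted, then a common nontrivial power would commute with $z$ and $z'$, hence with $c$, and so would $x$. Thus $x,y,c$ pairwise do not commute, and $x^n,y^n,c^n$ freely generate a free group for large $n$.

Conjugation by $z^n$ fixes $x^n$ and $c^n$, and it conjugates $y^n$ by $c^n$. So $\langle x^n,c^n,y^n\rangle\rtimes\langle z^n\rangle$ is the group of \cref{thm;NW}, with generators $x^n,z^n,z'^n,y^n$. This is a contradiction.
\end{proof}

\begin{lem}\label{lem;surfaces}
Let $z\in\Gamma$ have positive height and normalise two quasiconvex subgroups $A,A'\le G$. Suppose that it induces pseudo-Anosov automorphisms of both, and that $C=A\cap A'$ is trivial or cyclic. Then $\Gamma$ is not LERF.
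\end{lem}

\begin{proof}
Since $z$ normalises $C$, this subgroup is trivial or peripheral in each surface. It is separable in $A$ and $A'$ \cite{Scott}. By Gitik's combination theorem \cite[Thm.~1]{Gitik}, any subgroups $A_1\le A$ and $A_1'\le A'$ that contain $C$, and whose short elements lie in $C$, generate $A_1*_CA_1'$. We can thus choose such subgroups of finite index, corresponding to orientable surfaces.

Some power $z^k$ normalises $A_1$ and $A_1'$, centralises $C$, and induces orientation-preserving pseudo-Anosov maps of both surfaces. Then $\Gamma$ contains
\[ (A_1*_CA_1')\rtimes\langle z^k\rangle=(A_1\rtimes\langle z^k\rangle)*_{C\times\langle z^k\rangle}(A_1'\rtimes\langle z^k\rangle), \]
which is not LERF by \cref{thm;Sun}.
\end{proof}

Suppose $\Gamma$ acts on a tree on which $G$ acts cocompactly and without inversions. Every vertex $v$ is fixed by elements of positive height, and any two of these have powers that agree modulo $G_v$. We say that $v$ is of \emph{finite order}, or \emph{pseudo-Anosov}, if the automorphisms they induce on $G_v$ are.

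\begin{prop}\label{prop;splitting}
Assume that $\Gamma$ is LERF and acts on such a tree. Suppose that the vertex stabilisers in $G$ are nontrivial, and that the edge stabilisers in $G$ are either all trivial or all infinite cyclic. If each vertex is of finite order or pseudo-Anosov, then either $\phi$ has finite order, or $G=G_v$ for a pseudo-Anosov vertex $v$.
\end{prop}

\begin{proof}
Passing to a power of $\phi$, we may assume that $\Gamma$ acts trivially on the quotient graph. Vertex stabilisers in $G$ are quasiconvex because edge stabilisers are \cite{Bowditch}.

Suppose first that some vertex $v$ is pseudo-Anosov. If an edge $e=[v,w]$ has $G_e=G_w$, then $v$ and $w$ are in different orbits, and collapsing the orbit of $e$ does not change $G_v$. After finitely many collapses, either $G=G_v$, or there is an edge $e=[v,w]$ with $G_e\ne G_w$. We rule out the latter.

Let $z$ have positive height and fix $e$. If $w$ is pseudo-Anosov, then \cref{lem;surfaces} applies to $G_v$ and $G_w$. Otherwise, after passing to a power, $z$ acts on $G_w$ as conjugation by some $b\in G_w$. If $b\notin G_e$, put $y=b$. If $b\in G_e$, replace $z$ by $b^{-1}z$, which centralises $G_w$, and take any $y\in G_w\smallsetminus G_e$. In both cases $z$ commutes with $y$, so it fixes the distinct vertices $v$ and $yv$. Now \cref{lem;surfaces} applies to $G_v$ and $G_{yv}$.

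Suppose next that all vertices are of finite order. Choose $k\ge1$ so that each vertex $v$ is fixed by an element $z_v$ of height $k$ that centralises $G_v$. If $G_v$ is nonabelian, then $z_v$ is unique. It suffices to find an element of height $k$ that centralises $G$. This is clear if the tree is a point, so assume it is not.

Assume the edge stabilisers are infinite cyclic. If all $G_v$ are cyclic, then $G$ commensurates an infinite cyclic subgroup; so $G$ is cyclic and $\phi$ has finite order. Otherwise, let $v$ and $w$ have nonabelian stabilisers, with only cyclic stabilisers in between. Some nontrivial $c\in G$ fixes $[v,w]$. Both $z_v$ and $z_w$ centralise $c$, hence also the cyclic group $C_G(c)$. This group contains $z_v^{-1}z_w$, so $z_v$ and $z_w$ commute, and they are equal by \cref{lem;twist}. It follows that $z_v$ is the same for all $v$ with nonabelian stabiliser. Since $gz_vg^{-1}=z_{gv}$, this element centralises $G$.

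Assume finally that the edge stabilisers are trivial. Each edge $e$ is fixed by a unique element $t_e$ of height $k$. For an endpoint $v$ of $e$, write $t_e=z_vb$ with $b\in G_v$. Then $t_e$ commutes with $z_v$. It also commutes with a nontrivial element of $G_v$: with $b$ if $b\ne1$, and with all of $G_v$ otherwise. Using both endpoints, we see that $C_G(t_e)$ is nonabelian.

Let $e$ and $e'$ meet at $v$. If $G_v$ is nonabelian, then $t_e=z_v=t_{e'}$ by \cref{lem;twist}. If $G_v$ is cyclic, then $t_e$ and $t_{e'}$ commute, so again $t_e=t_{e'}$. Thus $t_e$ does not depend on $e$. Since $gt_eg^{-1}=t_{ge}$, it centralises $G$.
\end{proof}

All the pieces of the induction are now in place.

\begin{thm}\label{thm;torsionfree}
Let $G$ be a torsion-free hyperbolic group. Then $G\rtimes_\phi\Z$ is LERF if and only if either $\phi$ is pseudo-Anosov, or $\phi$ has finite order and $G$ is LERF.
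\end{thm}

\begin{proof}
The conditions are sufficient. Finite volume hyperbolic 3-manifold groups are LERF \cite{Agol,Wise}, and so is the direct product of a LERF group with $\Z$ \cite{AG}.

Conversely, assume $G\rtimes_\phi\Z$ is LERF. Then $G$ is LERF, and in particular residually finite. We show that $\phi$ has finite order or is pseudo-Anosov, by induction on the Kurosh--Grushko rank $n$ of $G$. This is clear if $G$ is trivial or cyclic.

If $n=1$ and $G$ is not cyclic, then $G$ is one-ended. Consider its canonical JSJ splitting over infinite cyclic groups \cite{Bowditch}, which for a closed surface group is a single surface vertex. A power of $\phi$ preserves this splitting, has finite order on the cyclic and rigid vertex groups, and induces homeomorphisms of the surfaces \cite{Sela,Levitt}. Refine the surface vertices along the Nielsen--Thurston reduction curves. For a further power of $\phi$, we get an invariant tree whose vertices are all of finite order or pseudo-Anosov, and \cref{prop;splitting} concludes.

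Now let $n\ge2$. By \cref{lem;telescope}, a positive power $\psi$ of $\phi$ is relatively fully irreducible for a system $\calB=(B_1,\dots,B_l)$ whose members have Kurosh--Grushko rank $<n$. Each $B_i$ is torsion-free hyperbolic, and its suspension is a subgroup of $G\rtimes_\phi\Z$. By induction, the automorphism induced on $B_i$ has finite order or is pseudo-Anosov.

Suppose $\calB$ has co-rank $\ge3$. By \cref{thm;irreducible}, $\psi$ is not relatively atoroidal. So \cref{thm;relative}(3) provides a tree to which \cref{prop;splitting} applies.

Suppose instead that $\calB$ has co-rank $2$. If $G=B_1*B_2$ or $G=B_1*\Z$, then a power of $\psi$ preserves the Bass--Serre tree with trivial edge stabilisers and vertex stabilisers conjugate to the $B_i$; see the proof of \cite[Thm.~4.2]{DKM}. Again \cref{prop;splitting} applies. In the remaining case, $\calB$ is empty and $G$ is free of rank two. Then $\psi$ is induced by a homeomorphism of the one-holed torus. It has no periodic proper free factor, hence no periodic nonperipheral simple closed curve, so it is pseudo-Anosov.
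\end{proof}

\section{Torsion, and one relator}

Torsion causes no difficulty here, because a LERF group is residually finite.

\begin{cor}\label{cor;main}
Let $G$ be a hyperbolic group. Then $\Gamma=G\rtimes_\phi\Z$ is LERF if and only if either $G$ is LERF and $\Gamma$ is virtually $G_0\times\Z$ for a finite index subgroup $G_0\le G$, or $\Gamma$ is virtua1ly the fundamental group of a finite volume hyperbolic 3-manifold.
\end{cor}

\begin{proof}
Sufficiency follows as in \cref{thm;torsionfree}. If $\Gamma$ is LERF, then $G$ is residually finite. It has finitely many conjugacy classes of finite subgroups, so it has a characteristic torsion-free subgroup $G_0$ of finite index. Apply \cref{thm;torsionfree} to the finite index subgroup $G_0\rtimes\Z$ of $\G_0 \cdot \Gamma=\Gamma$.
\end{proof}

If $\Gamma$ is hyperbolic and $G$ is infinite, then $\Gamma$ contains no $\Z^2$. This excludes both products and cusped manifolds, which proves item (2) of the corollary in the introduction.

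The last statement concerns extensions of $\Z$ by free groups that may have infinite rank.

\begin{cor}\label{cor;onerelator}
Let $\Gamma$ be a hyperbolic group with a finite index subgroup $\mathbb F\rtimes\Z$, where $\mathbb F$ is free of any rank. If $\Gamma$ is LERF, then it is locally quasiconvex. Moreover, a hyperbolic one-relator group is LERF if and only if it is locally quasiconvex.
\end{cor}

\begin{proof}
Suppose $\Gamma$ is LERF but not locally quasiconvex. By a theorem of Linton \cite[Cor.~1.2]{Linton}, it contains the mapping torus of an injective endomorphism of a nontrivial finitely generated free group. This subgroup is LERF, so the endomorphism is surjective. By \cref{thm;torsionfree}, the subgroup then contains $\Z^2$, which is impossible.

Every hyperbolic one-relator group is virtually compact special by \cite{OpenAI}, and hence is virtually of the form $\mathbb F\rtimes\Z$ by \cite{KL}. This gives one implication of the last assertion. The other is due to Linton \cite[Thm.~1.4, Cor.~1.6]{Linton}.
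\end{proof}

\end{document}
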